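\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem*{asm}{Assumption}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tcal}{\hat\tau^{\mathrm{cal}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[The efficiency bound for regression adjustment]{The efficiency bound for regression adjustment in completely randomized experiments with arbitrarily many covariates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper determines which variances can be guaranteed for the average treatment effect in a completely randomized experiment with fixed potential outcomes, heterogeneous effects, and any number of fixed covariates. A quadratic form in the potential outcomes is an asymptotic bound on the mean squared error of some estimator if and only if it satisfies a trace inequality. In that case it also bounds the variance of an exactly unbiased, asymptotically normal calibration estimator. We obtain the minimax risk among all estimators and the length of the shortest confidence intervals, with exact constants and no condition on the covariates. When the off-diagonal entries of the hat matrix are small, we derive unimprovable variance formulae in closed form. If the leverages are also nearly equal, the result is Neyman's formula with $n_1-p$, $n_0-p$ and $n-p$ in place of $n_1$, $n_0$ and $n$, and no guarantee in terms of residual variances is possible once $p$ reaches the size of the smaller arm.
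\end{abstract}

\maketitle

\section{Introduction}

Randomized experiments permit causal inference that rests on the assignment mechanism alone. In the design-based framework of Neyman (1923), the potential outcomes of $n$ units are fixed, $n_1$ units chosen at random are treated, and the other $n_0$ serve as controls. The difference in means then has variance
\begin{equation}
\frac{S_1^2}{n_1}+\frac{S_0^2}{n_0}-\frac{S_\tau^2}{n},\label{eq:neyman}
\end{equation}
where $S_1^2$, $S_0^2$ and $S_\tau^2$ are the variances of the two potential outcomes and of their difference. Most experiments also record covariates. In reply to Freedman (2008), Lin (2013) showed that when their number $p$ is fixed, a least squares fit in each arm attains (\ref{eq:neyman}) with the outcomes replaced by their population regression residuals.

Much recent work asks how large $p$ may be. Up to logarithms, Lin's variance is attained for $p=o(n^{2/3})$ by the bias correction of Lei and Ding (2021), and for $p=o(n^{3/4})$ by the cross-fitted estimator studied by Chiang, Matsushita and Otsu (2023). Chang, Middleton and Aronow (2024) and Lu, Yang and Wang (2025) reach $p=o(n)$. The last paper also proves asymptotic normality when $p$ is proportional to $n$. In that regime its variance has terms that remain even if the covariates fit the outcomes perfectly. Each of these results concerns a particular estimator. They do not say how much precision is necessarily lost when covariates are many, or which estimator loses least.

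This paper answers both questions. First, we characterize all quadratic variance formulae that can be guaranteed by any estimator, whether linear or not and biased or not. Each of them is guaranteed by an exactly unbiased and asymptotically normal estimator. This yields the exact asymptotic minimax risk over ellipsoids of populations, such as those given by a bound on the residual sum of squares or on a ridge loss. There is no condition on the dimension, rank or leverages of the covariates.

Second, we find unimprovable formulae in closed form for least squares and ridge adjustment, under conditions that can be checked on the hat matrix. For least squares with nearly equal leverages, the formula is
\begin{equation}
\frac{S_1^2}{n_1-p}+\frac{S_0^2}{n_0-p}-\frac{S_\tau^2}{n-p},\label{eq:df}
\end{equation}
where the three variances are now those of the residuals. No model is assumed for the outcomes or the covariates.

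Third, we give Wald intervals that are valid for all populations satisfying a mild tail condition and whose worst-case length over the ellipsoid cannot be reduced. We also show that the best of finitely many adjustments can be matched without ever losing to the difference in means. The general results extend to stratified experiments with large strata.

\subsection{Relationship to the literature}

Leave-one-out adjustment of experiments is due to Aronow and Middleton (2013), and our pilot sample uses the conditional splitting idea of Lu, Shi, Liu and Ding (2025). Zhao, Wang, Liu and Zhang (2024) connect second-order adjustments to the higher-order influence functions of Robins, Li, Tchetgen and van der Vaart (2008). Song (2025) develops corrections of every fixed order. With $p$ proportional to $n$, Wager, Du, Taylor and Tibshirani (2016) and Jiang, Li, Miao and Zhang (2023) compute variances under superpopulation models. In a Gaussian linear model, a factor $1/(n_1-p)$ is familiar from the mean of the inverse Wishart law. Here it is obtained from the randomization alone, together with a lower bound for all estimators.

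Sharp minimax results for bounded outcomes without covariates are given by Sudijono, Dobriban and Tchetgen Tchetgen (2026) and, among unbiased survey estimators, by Aronow and Lopatto (2026). Minimax linear estimation is studied by Cheng and Li (1983) for surveys and by Armstrong and Koles\'ar (2021) conditionally on the treatments. Our use of Gaussian least favorable priors follows Pinsker (1980), and our weights are a form of the range-restricted calibration weights of Deville and S\"arndal (1992). Two obstacles are specific to the present problem. The duality controls the covariance of the weights only up to a matrix of small trace, which may be very large in the direction of a given population. Also, the weights are a nonlinear function of the whole assignment, so existing finite population central limit theorems do not cover them.

The closed form is related to the asymptotic freeness of incoherent matrices from random coordinate projections (Anderson and Farrell, 2014; Kunisky, 2023). The recursion behind it is a linear analogue of memory-free message passing (\c{C}akmak and Opper, 2019; Dudeja, Lu and Sen, 2023). Niu, Garg, Derezi\'nski and Liao (2026) use leverage-dependent weights to debias subsampled least squares when the subsample size is at least of order $p\log p$.

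\section{Methodology}\label{sec:setup}

Unit $i=1,\ldots,n$ has fixed potential outcomes $y_i(1)$ and $y_i(0)$, and $Z$ is a fixed $n\times p$ matrix of covariates. The assignment $T\in\{0,1\}^n$ is uniform over vectors with $n_1$ ones. Let $\pi=\pi_1=n_1/n$ and $\pi_0=n_0/n$. We stack the potential outcomes with a change of sign,
\[
y=(y_1(1),\ldots,y_n(1),-y_1(0),\ldots,-y_n(0))',
\]
so that the average treatment effect is $\tau=\one'y/n$. The researcher observes $T$ and $Oy$, where $O=\diag(T_1,\ldots,T_n,1-T_1,\ldots,1-T_n)$. An estimator is any function of the data, the covariates and independent auxiliary randomness.

A \emph{variance formula} is a sequence of non-random positive semidefinite $2n\times2n$ matrices $Q=Q_n$ with bounded operator norms. It may depend on $Z$ in any way. We call $Q$ \emph{attainable} if for each $B<\infty$ there are estimators $\hat\tau$ such that
\[
\limsup_{n\to\infty}\ \sup_{\|y\|_\infty\le B}\ \{n\E(\hat\tau-\tau)^2-y'Qy/n\}\le0 .
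\]
For example, (\ref{eq:neyman}) and (\ref{eq:df}) both have the form $y'Qy/n^2$. The central quantity of the paper is
\begin{equation}
\Psi(\Sigma)=\E[\psi_\Sigma(T)],\qquad \psi_\Sigma(T)=\min_{w:\,Ow=w}(w-\one)'\Sigma(w-\one),\label{eq:Psi}
\end{equation}
defined for $\Sigma\succeq0$. If $y$ were drawn from $N(0,\Sigma)$, then $\psi_\Sigma(T)$ would be the conditional variance of $n\tau$ given the data. The function $\Psi$ is concave and homogeneous of degree one. We write $\Psi_L$ for its version with the additional constraint $\|w\|_\infty\le L$, and $[x]_L$ for $x$ clipped coordinatewise to $[-L,L]$.

Given $Q$, our estimator is built in three steps. It uses large tuning constants $B,L,K$ and small ones $\rho,\gamma,\varepsilon,\eta$.

\emph{Step 1: a least favorable covariance.} Let $\Sigma_*$ solve the concave program
\begin{equation}
\max\{\Psi_L(\Sigma)-\tr(Q\Sigma):\ \rho I\preceq\Sigma\preceq I\}.\label{eq:prog}
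\end{equation}

\emph{Step 2: calibration weights.} Let $\Phi$ be the standard normal distribution function and $t_\pi=\Phi^{-1}(\pi)$. If $G\sim N(0,I_n)$, treating the $n_1$ units with the smallest $G_i$ is a complete randomization. Take smooth functions $\varsigma:\mathbb R\to[0,1]$ and $\varphi:\mathbb R\to[-L,L]$ with bounded derivatives, such that $\varsigma=0$ on $(-\infty,\gamma]$, $\varsigma=1$ on $[2\gamma,\infty)$, and $|\varphi(x)-[x]_L|\le\gamma$. Let $O(G)$ be diagonal with entries $\varsigma(t_\pi-G_i)$ in the first block and $\varsigma(G_i-t_\pi)$ in the second. Define
\begin{equation}
w^0=0,\qquad w^{k+1}=O(G)\,\varphi\big(w^k-\Sigma_*(w^k-\one)\big),\qquad w=w^K,\qquad u=w-\one.\label{eq:w}
\end{equation}
This is a smoothed projected gradient iteration for the weights in $\Psi_L(\Sigma_*)$.

\emph{Step 3: a pilot correction.} Select $m_t=\lfloor\varepsilon n_t\rfloor$ units at random from arm $t$. Call the resulting set $R$ of $m=m_1+m_0$ units, with their assignments, the pilot. Draw $G_i$, $i\in R$, independently from $N(0,1)$. Draw $n-m$ further standard normal values, conditioned on the $(n_1-m_1)$-th smallest lying within $\gamma$ of $t_\pi$. Give the smallest $n_1-m_1$ of them, in random order, to the remaining treated units, and the others, in random order, to the remaining controls.

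Let $y^\flat$ be $y$ with both entries of each pilot unit set to zero. By construction $w'y^\flat$ involves only observed outcomes. Put $\bar u=\E[u\mid\text{pilot}]$ and define
\begin{equation}
n\hat\tau=m\hat\tau^{\mathrm{dif}}_R+w'y^\flat-\mathrm{HT}(\bar u\circ y^\flat)-(u-\bar u)'\hat v.\label{eq:est}
\end{equation}
Here $\hat\tau_R^{\mathrm{dif}}$ is the difference in means in the pilot, $\circ$ is the entrywise product, and $\mathrm{HT}(x)$ is the Horvitz--Thompson estimator of $\one'x$ in the experiment on the non-pilot units. The vector $\hat v$, given in (\ref{eq:v}), is computed from the pilot alone. It estimates the components of $y$ along which the weights are too variable or could produce a non-normal limit.

The calibration estimator $\tcal$ is (\ref{eq:est}) applied to $[y]_B$, plus the difference in means of $y-[y]_B$.

\section{Asymptotic theory}

\subsection{Efficiency bound}

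We use the following assumptions, neither of which involves the covariates.

\begin{asm}\
\begin{description}
\item[(i)] $\pi$ is non-random and bounded away from $0$ and $1$.
\item[(ii)] $\lim_{B\to\infty}\limsup_{n\to\infty}n^{-1}\sum_{i=1}^n y_i(t)^2\,1\{|y_i(t)|>B\}=0$ for $t=0,1$.
\end{description}
\end{asm}

Assumption (ii) holds if the potential outcomes have a bounded moment of some order greater than two.

\begin{thm}\label{thm:main}
Under Assumption (i), the following are equivalent for any variance formula $Q$.
\begin{description}
\item[(a)] $Q$ is attainable.
\item[(b)] $\sup_{0\preceq\Sigma\preceq I}\{\Psi(\Sigma)-\tr(Q\Sigma)\}=o(n)$.
\item[(c)] There are tuning sequences, not depending on $y$, for which $\tcal$ is exactly unbiased for every $y\in\mathbb R^{2n}$ and, along every sequence of populations satisfying Assumption (ii),
\[
\sigma_n^2:=n\V(\tcal)\le y'Qy/n+o(1),
\]
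with $\sqrt n(\tcal-\tau)/\sigma_n\overset{d}{\to}N(0,1)$ whenever $\liminf\sigma_n>0$.
\end{description}
\end{thm}

Thus a quadratic guarantee offered by any method, including a biased or machine learning method, is also available with exact unbiasedness and a normal limit. To turn this into an efficiency bound, let $\Theta_B=\{y:y'Qy\le n,\ \|y\|_\infty\le B\}$ and
\begin{equation}
V(Q)=\sup_{M<\infty}\ \limsup_{n\to\infty}\ \sup\{\Psi(\Sigma)/n:\ 0\preceq\Sigma\preceq MI,\ \tr(Q\Sigma)\le n\}.\label{eq:V}
\end{equation}

\begin{thm}\label{thm:minimax}
Under Assumption (i), for any variance formula $Q$,
\[
\sup_{B<\infty}\ \limsup_{n\to\infty}\ \inf_{\hat\tau}\ \sup_{y\in\Theta_B}n\E(\hat\tau-\tau)^2=V(Q),
\]
where the infimum is over all estimators. If $V(Q)<\infty$, then the formula $V(Q)Q$ is attainable, and its calibration estimator achieves the bound.
\end{thm}

Let $P$ be the projection on the columns of $Z$. The choice $Q^{\mathrm{res}}=\diag(I-P,I-P)$ gives the best guarantee that is proportional to the residual sum of squares. Replacing $I-P$ by $(I+ZZ'/\lambda)^{-1}$ gives the best guarantee proportional to a ridge loss, for any $p$. Off-diagonal blocks can express that the two arms have similar regression functions.

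\subsection{Closed-form variance formulae}

Let $H$ be a symmetric matrix with $0\preceq H\preceq I$, such as $P$ or a ridge or kernel hat matrix for the whole population. We add two conditions.

\begin{asm}\
\begin{description}
\item[(iii)] $\kappa:=\max_iH_{ii}\le\min(\pi_1,\pi_0)-c$ for a constant $c>0$.
\item[(iv)] $\sum_{i\ne j}H_{ij}^4=o(n)$.
\end{description}
\end{asm}

Both hold if $\kappa\to0$, as is assumed by Lei and Ding (2021) and Chiang, Matsushita and Otsu (2023). They also allow unequal leverages of order one, since (iv) holds whenever $\max_{i\ne j}|H_{ij}|\to0$. Let
\[
\tilde e_i(t)=\frac{\{(I-H)y(t)\}_i}{1-H_{ii}},\qquad \Lambda_{ij}=\frac{H_{ij}^2\,1\{i\ne j\}}{(1-H_{jj})^2},\qquad g(s)=s(I-s\Lambda)^{-1}\one,
\]
and $r=n_0/n_1$. Define $Q_H$ by
\begin{equation}
y'Q_Hy=\sum_{i=1}^n\big\{g_i(r)\tilde e_i(1)^2+g_i(1/r)\tilde e_i(0)^2-2g_i(-1)\tilde e_i(1)\tilde e_i(0)\big\}.\label{eq:QH}
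\end{equation}

\begin{thm}\label{thm:closed}
Under Assumptions (i), (iii) and (iv), $Q_H$ is an attainable variance formula and $V(Q_H)=1$. Moreover, every attainable $Q\preceq Q_H$ satisfies $\tr(Q_H-Q)=o(n)$.
\end{thm}

For $H=P$, formula (\ref{eq:QH}) involves the outcomes only through their residuals, and it reduces to Lin's variance as $\kappa\to0$. It simplifies when the leverages are nearly equal. Let $e(t)=(I-P)y(t)$, $S_t^2=\|e(t)\|^2/n$ and $S_\tau^2=\|e(1)-e(0)\|^2/n$. Let $y'Q^{\mathrm{df}}y/n^2$ equal (\ref{eq:df}), and let $Q^{\mathrm N}$ be obtained by dropping the term in $S_\tau^2$.

\begin{cor}\label{cor:df}
Suppose that Assumption (i) holds, $P$ has rank $p$, and, with $\alpha=p/n$,
\begin{equation}
\sum_{i,j}(P_{ij}-\alpha1\{i=j\})^4=o(n).\label{eq:flat}
\end{equation}
\begin{description}
\item[(a)] If $p\le\min(n_1,n_0)-cn$ for some $c>0$, then $Q^{\mathrm{df}}$ is attainable and $V(Q^{\mathrm{df}})=V(Q^{\mathrm N})=1$.
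\item[(b)] If $p\ge\min(n_1,n_0)-o(n)$, then $V(Q^{\mathrm{res}})=\infty$.
\end{description}
\end{cor}

With equal arms, equal residuals and $p=n/4$, formula (\ref{eq:df}) is twice Lin's variance. Condition (\ref{eq:flat}) holds in probability for independent Gaussian covariates. Equal leverages alone do not suffice. Suppose that $Z$ consists of indicators of groups of a fixed size $k$, so that every leverage is $1/k$. For $\Sigma=\diag(P,0)$ we have $\tr(Q^{\mathrm{res}}\Sigma)=0$, while $\psi_\Sigma(T)$ is $k$ times the number of groups with no treated unit. Hence $V(Q^{\mathrm{res}})=\infty$ for every $k$.

\subsection{Variance estimation}

Call a symmetric matrix $Q$ \emph{estimable} if $y'Qy$ contains no product $y_i(1)y_i(0)$. Examples are $Q^{\mathrm{res}}$ and $Q^{\mathrm N}$. Let $\pi_a$ be the probability that coordinate $a$ of $y$ is observed, and define
\begin{equation}
\hat q=\tilde y'Q\tilde y-\sum_{a=1}^{2n}(1-\pi_a)Q_{aa}\tilde y_a^2,\qquad \tilde y_a=O_{aa}y_a/\pi_a.\label{eq:qhat}
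\end{equation}

\begin{thm}\label{thm:ci}
Suppose that Assumption (i) holds, $Q$ is an estimable variance formula, and $V=V(Q)\in(0,\infty)$. Fix $z>0$, and let $\tcal$ be the calibration estimator for $VQ$.
\begin{description}
\item[(a)] The interval $\tcal\pm z\{V\max(\hat q,0)\}^{1/2}/n$ has asymptotic coverage at least $2\Phi(z)-1$ along every sequence satisfying Assumption (ii) and $\liminf y'Qy/n>0$. Uniformly on each $\Theta_B$, its expected length is at most $\{2z\sqrt V+o(1)\}/\sqrt n$.
\item[(b)] If for each $B$ the intervals $I_{n,B}$ have asymptotic coverage at least $2\Phi(z)-1$ uniformly on $\Theta_B$, then $\sup_B\limsup_n\sup_{y\in\Theta_B}\sqrt n\,\E|I_{n,B}|\ge2z\sqrt V$.
\end{description}
\end{thm}

Coverage does not require the population to lie in the ellipsoid. The statistic $\hat q$ can also be used to choose among adjustments.

\begin{cor}\label{cor:noharm}
Suppose that Assumption (i) holds, $J$ is fixed, $Q_1,\ldots,Q_J$ are attainable, and each $Q_j-Q_1$ is estimable. Then a combination of their calibration estimators has all the properties in Theorem \ref{thm:main}(c), with $\min_jy'Q_jy$ in place of $y'Qy$.
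\end{cor}

The coefficient of $y_i(1)y_i(0)$ in (\ref{eq:QH}) is $-2\{(I+\Lambda)g(-1)\}_i=2$. The same is true of $n^2$ times (\ref{eq:neyman}). Hence a single unbiased estimator is asymptotically no worse than the difference in means and attains the smallest of finitely many formulae (\ref{eq:QH}), for different sets of covariates or ridge penalties.

These results are of first order. The tuning sequences vary slowly, and we give neither rates of convergence nor simulation evidence. The lower bounds concern quadratic guarantees, and they do not exclude gains from other structure, such as sparsity.

\section{Stratified randomized experiments with large strata}

Suppose that there is a fixed number of strata, each with size of order $n$. Complete randomizations are run independently in them, with treated fractions $\pi^{(s)}$ bounded away from $0$ and $1$. Define $\Psi$ by (\ref{eq:Psi}) under this design. Then Theorems \ref{thm:main}, \ref{thm:minimax} and \ref{thm:ci} and Corollary \ref{cor:noharm} remain true. Since $Q$ need not be block diagonal, the adjustment may pool information across strata.

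Indeed, the proofs use the law of $T$ only through the ranking of $G$, the coupling in Lemma \ref{lem:couple}, and the variance of a simple random sample total. It suffices to rank $G$ within each stratum, with threshold $\Phi^{-1}(\pi^{(s)})$, and to form the pilot, the coupling, the differences in means and the Horvitz--Thompson estimators stratum by stratum.

\appendix
\section{Mathematical appendix}

\textbf{Notation:} $\|\cdot\|$ is the Euclidean or operator norm, and $\|\cdot\|_F$ and $\|\cdot\|_*$ are the Frobenius and nuclear norms. We write $|A|_4^4=\sum_{i,j}A_{ij}^4$. For symmetric $A$, the positive part $A_+$ satisfies $\tr A_+=\max_{0\preceq\Sigma\preceq I}\tr(A\Sigma)$. Constants $C,c>0$ do not depend on $n$ or on the tuning constants. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $n\to\infty$ with the tuning constants fixed. We use three known facts.

\begin{description}
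\item[(F1)] For $G\sim N(0,I)$ and locally Lipschitz $f=f(G)$, we have $\V(f)\le\E\|\nabla f\|^2$ and $\E(f-\E f)^4\le C\E\|\nabla f\|^4$ (Pisier, 1986).
\item[(F2)] If $f$ is twice continuously differentiable with $\E f^4<\infty$, the total variation distance from $f(G)$ to the normal law with the same mean and variance is at most $2\sqrt5\,(\E\|\nabla f\|^4\,\E\|\nabla^2f\|^4)^{1/4}/\V(f)$ (Chatterjee, 2009, Theorem 2.2).
\item[(F3)] Let $T_i$ be independent Bernoulli$(\pi)$ and $\chi_i=(T_i-\pi)/\sqrt{\pi(1-\pi)}$. Let $\E_i$ be expectation over $T_i$, and $\partial_if=\E_i[\chi_if]$. Then $\E(f-\E f)^4\le C\E\{\sum_i(\partial_if)^2\}^2$ (Boucheron, Bousquet, Lugosi and Massart, 2005). If $f$ is a polynomial of degree at most $k$, then $\E f^4\le C^k(\E f^2)^2$ (O'Donnell, 2014, Chapter 10).
\end{description}

\subsection{Proof of Theorem \ref{thm:main}}

Statement (c) implies (a), since every uniformly bounded sequence of populations satisfies Assumption (ii).

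\subsubsection{Proof that (a) implies (b)}

Let $\xi\sim N(0,\Sigma)$ be independent of $T$, with $\Sigma\preceq MI$, and put $y=[\xi]_B$. There are numbers $\eta_B>0$, depending only on $B$ and $M$ and tending to zero as $B\to\infty$, such that
\begin{equation}
\E\|\xi-y\|^2\le\eta_B^2n,\qquad\E\{\one'(\xi-y)\}^2\le\eta_B^2n.\label{pf:clip}
\end{equation}
The first bound holds coordinate by coordinate. For the second, the mean is zero by symmetry, and (F1) bounds the variance by $M\sum_a\mathbb P(|\xi_a|>B)$.

The data are a function of $(T,O\xi)$, and given $(T,O\xi)$ the variable $\one'\xi$ is normal with variance $\psi_\Sigma(T)$. Hence every estimator has $\E(n\hat\tau-\one'\xi)^2\ge\Psi(\Sigma)$. Take $M=1$. By (a) and (\ref{pf:clip}), uniformly in $\Sigma$,
\[
\{\Psi(\Sigma)/n\}^{1/2}\le\{\E[y'Qy]/n+o(1)\}^{1/2}+\eta_B\le\{\tr(Q\Sigma)/n\}^{1/2}+C\eta_B+o(1).
\]
Since $\tr(Q\Sigma)\le Cn$ and $B$ is arbitrary, (b) follows.

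\subsubsection{Proof that (b) implies (c)}

Fix $B\ge1$ and $\eta,\varepsilon,\delta\in(0,1/2)$, and choose $\rho,L,K,\gamma$ from Lemma \ref{lem:weights} for this $\delta$. Until the last paragraph we assume $\|y\|_\infty\le B$. All bounds are uniform over such $y$.

\emph{The pilot correction.} Let $\V(u)$ be the covariance matrix of $u$ under $G\sim N(0,I)$, and put
\[
U=(Q+\eta I)^{1/2},\qquad\Gamma=U^{-1}\V(u)U^{-1}.
\]
Lemma \ref{lem:weights} and (F1) give $\|\Gamma\|=O(1)$ and $\tr(\Gamma-I)_+\le\delta n/\eta$. Let $\Pi$ project on the eigenvectors of $\Gamma$ with eigenvalues above $1+\eta$. Then
\begin{equation}
\tr(\Pi\Gamma)\le2\delta n/\eta^2,\qquad\|(I-\Pi)\Gamma\|\le1+\eta.\label{pf:Pi}
\end{equation}
With $\mathcal A$ as in Lemma \ref{lem:weights}, define
\[
\mathcal D=\{(I-\Pi)U^{-1}a:a\in\mathcal A\},\qquad\mathcal K=\{x:|d'x|\le n^{3/8}\text{ for all }d\in\mathcal D\}.
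\]
Let $P_{\mathcal K}$ be the Euclidean projection on the convex set $\mathcal K$, and $\mathcal S(x)=x-P_{\mathcal K}(x)$. The vector $\mathcal S(x)$ lies in the span of $\mathcal D$, so $\Pi\mathcal S(x)=0$. Let $\tilde y$ have entries $(n/m_t)y_a$ at the coordinates observed in arm $t$ of the pilot, and zero elsewhere. Then $\E\tilde y=y$. We set
\begin{equation}
\hat v=(1-\varepsilon)U^{-1}\{\Pi U\tilde y+\mathcal S(U\tilde y)\}.\label{eq:v}
\end{equation}

\emph{Unbiasedness.} Let $\tau_R$ be the average effect in $R$. Since $n\tau=m\tau_R+\one'y^\flat$,
\begin{equation}
n(\hat\tau-\tau)=m(\hat\tau_R^{\mathrm{dif}}-\tau_R)-\{\mathrm{HT}(\bar u\circ y^\flat)-\bar u'y^\flat\}+(u-\bar u)'(y^\flat-\hat v).\label{pf:dec}
\end{equation}
Given $R$, the assignments in $R$ and in its complement are independent complete randomizations. Thus the first term has mean zero given $R$, and the other two have mean zero given the pilot.

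\emph{The first two terms.} Given the pilot, $G$ is a standard normal vector conditioned on an event whose complement has exponentially small probability. We may therefore couple it with a standard normal vector that is independent of the pilot and equals $G$ outside an event of exponentially small probability. All vectors involved have norm $O(\sqrt n)$. Hence, with an error of $o(1)$ in $L^2$, we may use this vector in the third term of (\ref{pf:dec}) and replace $\bar u$ by the unconditioned mean $\E u$.

By Lemma \ref{lem:weights}, $\|\E u\|^2\le\|\E[uu']\|\le\|Q\|+\delta n$. The variance formula for simple random sampling then bounds the second moments of the first two terms of (\ref{pf:dec}) by $CB^2\varepsilon n$ and $CB^2\delta n+o(n)$.

\emph{The third term.} Let $x=Uy$ and $\tilde x=U\tilde y$, and define the non-random vector
\[
\zeta=(1-\varepsilon)U^{-1}(I-\Pi)P_{\mathcal K}(x).
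\]
Then
\begin{align}
y^\flat-\hat v-\zeta={}&\{y^\flat-(1-\varepsilon)y\}-(1-\varepsilon)U^{-1}\Pi(\tilde x-x)\nonumber\\
&-(1-\varepsilon)U^{-1}\{\mathcal S(\tilde x)-\mathcal S(x)\}.\label{pf:three}
\end{align}
Each of the three pieces $h$ on the right is a function of the pilot, so $\E\{(u-\E u)'h\}^2=\E[h'\V(u)h]$. We bound these in turn.

The first piece has $\E[hh']\preceq CB^2\varepsilon I$ for large $n$, and $\tr\V(u)\le\tr Q+\delta n\le Cn$. It contributes at most $CB^2\varepsilon n$. Next, $\V(\tilde x)\preceq CB^2\varepsilon^{-1}I$, so by (\ref{pf:Pi}) the second piece contributes at most $CB^2\delta n/(\varepsilon\eta^2)$.

For the third piece, the variational inequality for a convex projection gives
\[
\|\mathcal S(\tilde x)-\mathcal S(x)\|^2\le\{\mathcal S(\tilde x)-\mathcal S(x)\}'(\tilde x-x),
\]
and also $\mathcal S(x)'k\le\mathcal S(x)'P_{\mathcal K}(x)\le\|x\|^2$ for every $k\in\mathcal K$. The same holds for $\tilde x$. Taking $k$ proportional to $\pm(\tilde x-x)$, we obtain
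\[
\|\mathcal S(\tilde x)-\mathcal S(x)\|^2\le(\|x\|^2+\|\tilde x\|^2)\,n^{-3/8}\max_{d\in\mathcal D}|d'(\tilde x-x)|.
\]
By Lemma \ref{lem:couple}(b) the right side has mean $O(n^{7/8})$. Since $\|\Gamma\|=O(1)$, this piece contributes $o(n)$.

We have shown that $n(\hat\tau-\tau)=F+\mathrm{Rem}$, where $F=(u-\E u)'\zeta$ and
\begin{equation}
\E[\mathrm{Rem}^2]\le CB^2\{\varepsilon+\delta/(\varepsilon\eta^2)\}n+o(n).\label{pf:rem}
\end{equation}
Since $0\in\mathcal K$, we have $\|P_{\mathcal K}(x)\|\le\|x\|$, and (\ref{pf:Pi}) gives
\begin{equation}
\V(F)\le(1+\eta)\|x\|^2\le y'Qy+CB^2\eta n.\label{pf:varF}
\end{equation}
Moreover $\|\zeta\|=O(\sqrt n)$ and $\max_{a\in\mathcal A}|a'\zeta|\le n^{3/8}$. Lemma \ref{lem:weights} yields $\|\nabla F\|=O(\sqrt n)$ and $\E\|\nabla^2F\|^4=o(n^2)$. Therefore the bounded Lipschitz distance between the law of $F/\sqrt n$ and $N(0,\V(F)/n)$ tends to zero. This follows from (F2) along subsequences on which $\V(F)/n$ is bounded away from zero, and it is trivial when $\V(F)/n\to0$.

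\emph{The tuning sequences.} For each integer $j$, take $B=j$ and choose $\eta$, $\varepsilon$ and then $\delta$ small. By the above, for all $n$ beyond some $N_j$ and all $\|y\|_\infty\le j$, we have $\E[\mathrm{Rem}^2]\le n/j$ and $\V(F)\le y'Qy+n/j$, and the distance to normality is at most $1/j$. Let $j=j(n)\to\infty$ so slowly that $n\ge N_{j(n)}$, and use the difference in means for $n<N_1$. The estimator $\tcal$ is unbiased for every $y$, because both of its parts are. Under Assumption (ii), $\|y\|^2=O(n)$ and $\|y-[y]_{j(n)}\|^2=o(n)$. Hence the added difference in means has variance $o(1/n)$, and clipping changes $y'Qy$ by $o(n)$. This proves (c). \qed

\subsection{Proof of Theorem \ref{thm:minimax}}

Write $V=V(Q)$ and first suppose $V<\infty$. Fix $\eta>0$. If $0\preceq\Sigma\preceq I$ and $s=\max\{\tr(Q\Sigma)/n,\eta\}$, then $\Sigma/s$ is feasible in (\ref{eq:V}) with $M=1/\eta$. By homogeneity, $\Psi(\Sigma)\le V\tr(Q\Sigma)+V\eta n+o(n)$, uniformly in $\Sigma$. Thus $VQ$ satisfies Theorem \ref{thm:main}(b), which proves the upper bound.

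For the lower bound, let $0<v<V$. After rescaling, there are $M$, $\epsilon>0$ and, along a subsequence, matrices $0\preceq\Sigma\preceq MI$ with
\begin{equation}
\Psi(\Sigma)\ge vn,\qquad\tr(Q\Sigma)\le(1-\epsilon)n.\label{pf:lf}
\end{equation}
Take $\xi$ and $y$ as in (\ref{pf:clip}). By (F1), $\V(\xi'Q\xi)=O(n)$ and $\V(\|\xi-y\|)\le M$. Hence $\mathbb P(y\in\Theta_B)\to1$ for all large $B$.

Let $\ell_A(s)=\min(s^2,A)$ and $N\sim N(0,1)$. Under a normal law, the expectation of this loss is smallest when it is centered at the mean. Therefore
\[
\E\,\ell_A\{(n\hat\tau-\one'\xi)/\sqrt n\}\ge\E\,\ell_A\{(\psi_\Sigma(T)/n)^{1/2}N\}\ge v-\E(2MN^2-A)_+,
\]
where we used $\psi_\Sigma(T)\le2Mn$. Since $\ell_A^{1/2}$ is $1$-Lipschitz, the square root of the left side is at most $\{\sup_{\Theta_B}n\E(\hat\tau-\tau)^2+o(1)\}^{1/2}+\eta_B$. Let $n$, $B$ and $A$ tend to infinity in this order, and then let $v\uparrow V$. \qed

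\subsection{Proof of Theorem \ref{thm:closed}}\label{sec:pfclosed}

We work in a setting that also covers Corollary \ref{cor:df}. Let $D$ be diagonal with $1-\min(\pi_1,\pi_0)+c\le D_{ii}\le1$, and put
\[
A=(I-H)D^{-1},\qquad\Omega=A-I,\qquad\Lambda=\Omega\circ\Omega.
\]
Suppose that $|\Omega|_4^4=o(n)$, and that there are nonnegative vectors $d_0=\one,d_1,\ldots$ such that, for each $k$,
\begin{equation}
\|\Lambda^k\one-d_k\|=o(\sqrt n),\qquad\max(r,1/r)^k\|d_k\|_\infty\le(1-c)^k.\label{pf:dk}
\end{equation}
Let $g(s)=\sum_{k\ge0}s^{k+1}d_k$, $\nu_1=\sqrt r$ and $\nu_0=-1/\sqrt r$. Let $Q^*$ have blocks $A\diag\{g(\nu_t\nu_{t'})\}A'$. Each term of the series contributes a positive semidefinite matrix, so $Q^*$ is a variance formula.

For Theorem \ref{thm:closed}, take $D_{ii}=1-H_{ii}$ and $d_k=\Lambda^k\one$. Since $H^2\preceq H$ and $\kappa<1/2$, the $i$-th row sum of $\Lambda$ is at most $H_{ii}(1-H_{ii})/(1-\kappa)^2\le\kappa/(1-\kappa)$. Thus Assumption (iii) gives (\ref{pf:dk}), and $Q^*=Q_H$.

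\subsubsection{Attainability}

Let $X=\diag(\chi_1,\ldots,\chi_n)$ and $x_k=(\Omega X)^k\one$. Note that $\nu_t\chi_i=1\{T_i=t\}/\pi_t-1$. Define
\[
v_t^K=\sum_{k=0}^K\nu_t^{k+1}Xx_k=\nu_tX(\one+\Omega v_t^{K-1}),\qquad\hat u_t=v_t^K+\Omega v_t^{K-1}.
\]
Substituting the two values of $\nu_t\chi_i$ gives
\begin{equation}
\hat u_{t,i}=-1\ \text{ if }T_i\ne t,\qquad v^K_{t,i}-(1-\pi_t)\hat u_{t,i}=1-\pi_t\ \text{ if }T_i=t.\label{pf:id}
\end{equation}
By the first identity, $\hat u+\one$ is feasible in (\ref{eq:Psi}), where $\hat u=(\hat u_1',\hat u_0')'$. Also $\hat u_t=Av_t^K-\varrho_t$, with $\varrho_t=\nu_t^{K+1}\Omega Xx_K$. By Lemma \ref{lem:paths} and (\ref{pf:dk}), there are $\delta_K\to0$ such that, for each $K$ and all large $n$,
\begin{equation}
\|\E[\hat u\hat u']-Q^*\|_*\le\delta_Kn,\qquad\E\|\varrho_t\|^2\le\delta_Kn,\qquad\E\|v_t^K\|^2\le Cn,\label{pf:cov}
\end{equation}
and $\|\E\hat u\|=o(\sqrt n)$. Hence $\Psi(\Sigma)\le\tr(Q^*\Sigma)+\delta_Kn$ for $0\preceq\Sigma\preceq I$. By Theorem \ref{thm:main}, $Q^*$ is attainable, and $V(Q^*)\le1$.

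\subsubsection{Lower bound}

For small $\lambda>0$, let
\[
N_\lambda=(I-H+\lambda I)^{-1},\qquad\Sigma_t=N_\lambda-(1-\pi_t)D^{-1}.
\]
Since $N_\lambda\succeq I/(1+\lambda)$ and $(1-\pi_t)/D_{ii}\le1-c$, we have $\Sigma_t\succeq cN_\lambda$ after decreasing $c$. Direct calculation gives
\[
\Sigma_t\hat u_t=D^{-1}\{v_t^K-(1-\pi_t)\hat u_t\}-N_\lambda f_t,\qquad f_t=\lambda D^{-1}v_t^K+\varrho_t.
\]
Let $u+\one$ be any feasible vector in (\ref{eq:Psi}). Then $h_t=u_t-\hat u_t$ is supported on arm $t$. By (\ref{pf:id}),
\begin{align*}
u_t'\Sigma_tu_t-\hat u_t'\Sigma_t\hat u_t&\ge2(1-\pi_t)\one'D^{-1}h_t-2h_t'N_\lambda f_t+c\,h_t'N_\lambda h_t\\
&\ge2(1-\pi_t)\one'D^{-1}h_t-\|f_t\|^2/(c\lambda).
\end{align*}
No unit is in both arms, so $(u_1+\one)'(u_0+\one)=0$. That is, $u_1'u_0=-n-\one'u$ is affine in $u$.

Now let $a_1,a_0,\beta\ge0$ be bounded numbers such that
\[
\Sigma=\begin{pmatrix}a_1\Sigma_1&-\beta I\\-\beta I&a_0\Sigma_0\end{pmatrix}\succeq0.
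\]
It follows that there is a non-random vector $\ell$, with $\|\ell\|^2\le Cn$, such that
\[
u'\Sigma u\ge\hat u'\Sigma\hat u+\ell'(u-\hat u)-C(\|f_1\|^2+\|f_0\|^2)/\lambda.
\]
We also have $\ell'u+(\ell'u)^2/(\lambda n)\ge-\lambda n/4$. Minimize over $u$, take expectations, and apply (\ref{pf:cov}) with $\delta_K\le\lambda^2$. Since $\|\Sigma\|\le C/\lambda$, this gives
\begin{equation}
\Psi(\Sigma^+)\ge\tr(Q^*\Sigma)-C\lambda n-o(n),\qquad\Sigma^+=\Sigma+\ell\ell'/(\lambda n).\label{pf:low}
\end{equation}
For fixed $\lambda$, the matrix $\Sigma^+$ has bounded norm, and $\tr(Q\Sigma^+)=\tr(Q\Sigma)+O(1)$ for every variance formula $Q$.

Take $a_1=a_0=1$ and $\beta=0$. Then $\Sigma\succeq cI$ and $\tr(Q^*\Sigma)\ge cn$. Rescaling $\Sigma^+$ and letting $\lambda\to0$ gives $V(Q^*)\ge1$. If $Q\preceq Q^*$ is attainable, then (\ref{pf:low}) and Theorem \ref{thm:main}(b) yield
\[
c\tr(Q^*-Q)\le\tr\{(Q^*-Q)\Sigma\}\le C\lambda n+o(n).
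\]
Since $\lambda$ is arbitrary, the proof is complete. \qed

\subsection{Proof of Corollary \ref{cor:df}}

In Section \ref{sec:pfclosed}, take $H=\theta P$ and $D=(1-\theta\alpha)I$, where $\theta\in[0,1]$ and $\theta\alpha\le\min(\pi_1,\pi_0)-c$. Then $\Omega=-\theta(P-\alpha I)/(1-\theta\alpha)$, and (\ref{eq:flat}) gives $|\Omega|_4^4=o(n)$ and $\sum_i(P_{ii}-\alpha)^2=o(n)$. The $i$-th row sum of $\Lambda$ is $\theta^2\{P_{ii}(1-2\alpha)+\alpha^2\}/(1-\theta\alpha)^2$, and $\|\Lambda\|\le C$. Hence (\ref{pf:dk}) holds with
\[
d_k=\mu^k\one,\qquad\mu=\frac{\theta^2\alpha(1-\alpha)}{(1-\theta\alpha)^2}\le\frac{\theta\alpha}{1-\theta\alpha},\qquad g_i(s)=\frac s{1-s\mu}.
\]

For (a), take $\theta=1$. Then
\[
\frac{g_i(\nu_t^2)}{(1-\alpha)^2}=\frac1{\pi_t-\alpha}-\frac1{1-\alpha},\qquad\frac{g_i(-1)}{(1-\alpha)^2}=-\frac1{1-\alpha},
\]
so $Q^*=Q^{\mathrm{df}}$. This proves the claims about $Q^{\mathrm{df}}$, and $V(Q^{\mathrm N})\le1$ because $Q^{\mathrm N}\succeq Q^{\mathrm{df}}$. On the range of $I-P$, the matrix $\Sigma_t$ acts as its smallest eigenvalue, which is bounded away from zero. Let $a_t$ be the reciprocal of that eigenvalue, and let $\beta=1$. Then $\Sigma\succeq0$, and $e(1)=e(0)$ almost surely under $N(0,\Sigma)$. Hence $\tr(Q^{\mathrm N}\Sigma)=\tr(Q^{\mathrm{df}}\Sigma)\ge cn$, and (\ref{pf:low}) gives $V(Q^{\mathrm N})\ge1$.

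For (b), we may assume $\pi\le1/2$. Fix a small $\epsilon>0$ and take $\theta=(\pi-\epsilon)/\alpha$, which is at most one for large $n$. Let $a_1=1$ and $a_0=\beta=0$. On the range of $I-P$, the matrix $\Sigma_1$ is at most $1-(1-\pi)/(1-\pi+\epsilon)\le2\epsilon$. Thus $\tr(Q^{\mathrm{res}}\Sigma)\le2\epsilon n$. On the other hand, $\tr\{(I-H)^2\}=n(1-\theta\alpha)^2(1+\mu)$. Up to an error that vanishes with $\lambda$ uniformly in $n$, the quantity $\tr(Q^*\Sigma)/n$ therefore equals
\[
\frac{r}{1-r\mu}\cdot\frac{1-(1-\pi)(1+\mu)}{1-\theta\alpha}=\frac{1-\pi}{1-\theta\alpha}\ge\frac12.
\]
For small $\lambda$, (\ref{pf:low}) gives $\Psi(\Sigma^+)\ge n/3$. Using $\Sigma^+/(3\epsilon)$ in (\ref{eq:V}) shows that $V(Q^{\mathrm{res}})\ge1/(9\epsilon)$, and $\epsilon$ is arbitrary. \qed

\subsection{Proof of Theorem \ref{thm:ci}}

Lemma \ref{lem:couple}(c) with $m_t=n_t$ gives $\E|\hat q-y'Qy|=o(n)$, uniformly over $\|y\|_\infty\le B$. Replacing $y$ by $[y]_B$ changes both $\hat q$ and $y'Qy$ by at most $C\|y\|\,\|y-[y]_B\|$, so the same conclusion holds under Assumption (ii). Part (a) now follows from Theorem \ref{thm:main}(c), with Chebyshev's inequality along subsequences on which $\sigma_n\to0$.

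For (b), take $v<V$ close to $V$ and $\Sigma$ as in (\ref{pf:lf}). Apply Lemma \ref{lem:weights} to $VQ$, and let $T$ mark the $n_1$ smallest coordinates of $G$. With probability tending to one, $w$ is feasible in (\ref{eq:Psi}), and then $\psi_\Sigma(T)\le u'\Sigma u$. Also $\E[u'\Sigma u]\le(V+M\delta)n$, and $\V(u'\Sigma u)=O(n)$ by (F1). Since $\delta$ is arbitrary and $\psi_\Sigma/n$ is bounded, $\E(\psi_\Sigma/n-V)_+\to0$. Together with $\E[\psi_\Sigma]/n\ge v$, this gives
\[
\mathbb P(\psi_\Sigma/n<V-\iota)\le\iota+o(1),\qquad\iota=(V-v)^{1/2}.
\]
Draw $\xi$ and $y$ as in (\ref{pf:clip}), with $B$ large, and extend $I_{n,B}$ by $(\eta_B/n)^{1/2}$ at each end. The extended interval covers $\one'\xi/n$ with probability at least $2\Phi(z)-1-\eta_B-o(1)$. Given $(T,O\xi)$, an interval of length $l/\sqrt n$ covers it with probability at most $2\Phi\{l/(2\sqrt{\psi_\Sigma/n})\}-1$, which is concave in $l$. Restricting to the event $y\in\Theta_B$ and using Jensen's inequality,
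\[
2\Phi(z)-\eta_B-\iota-o(1)\le2\Phi\left(\frac{\sup_{\Theta_B}\sqrt n\,\E|I_{n,B}|+2\eta_B^{1/2}}{2\sqrt{V-\iota}}\right).
\]
Let $n\to\infty$, $B\to\infty$ and $v\uparrow V$. \qed

\subsection{Proof of Corollary \ref{cor:noharm}}

For $\|y\|_\infty\le B$, construct (\ref{eq:est}) for each $Q_j$ with the same pilot and the same $G$, using the smallest $\gamma$ in the conditioning event. Let $\hat q_j$ estimate $y'(Q_j-Q_1)y$ from the pilot, as in Lemma \ref{lem:couple}(c). Average the $J$ estimators with weights $\hat\omega_j\propto\exp\{-\hat q_j/(\eta n)\}$. The first term in (\ref{pf:dec}) is common to all $j$, and the others have mean zero given the pilot. So the average is unbiased.

Let $\omega_j\propto\exp\{-y'Q_jy/(\eta n)\}$. Then $\hat\omega_j-\omega_j\to0$ in $L^2$, and $\hat\omega_j$ is independent of the leading term $F_j$. Hence the error of the average, multiplied by $n$, is $F=\sum_j\omega_jF_j$ plus a remainder satisfying (\ref{pf:rem}). The function $F$ inherits the gradient and Hessian bounds of the $F_j$. By convexity and (\ref{pf:varF}),
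\[
\V(F)\le\sum_j\omega_jy'Q_jy+CB^2\eta n\le\min_jy'Q_jy+(\log J+CB^2)\eta n.
\]
The last paragraph of the proof of Theorem \ref{thm:main} completes the argument. \qed

\subsection{Auxiliary lemmas}

\begin{lem}\label{lem:weights}
Suppose that Assumption (i) and Theorem \ref{thm:main}(b) hold, and let $G\sim N(0,I_n)$. For every $\delta>0$ there are $\rho,L,K,\gamma$, not depending on $n$, for which the weights (\ref{eq:w}) satisfy the following.
\begin{description}
\item[(a)] $\tr(\E[uu']-Q)_+\le\delta n$ for all large $n$.
\item[(b)] $\sup_G\|\nabla w\|=O(1)$.
\item[(c)] There is a non-random set $\mathcal A$ of $O(n)$ vectors of norm $O(1)$ such that $\|\zeta\|=O(\sqrt n)$ and $\max_{a\in\mathcal A}|a'\zeta|=o(\sqrt n)$ imply $\E\|\nabla^2(\zeta'w)\|^4=o(n^2)$.
\end{description}
\end{lem}

\begin{proof}
For a random vector $w$, write $\mathcal E(w)=n^{-1}\tr(\E[(w-\one)(w-\one)']-Q)_+$. Since $\E\|w-\one\|^2\le\tr Q+n\mathcal E(w)$, the Cauchy--Schwarz inequality shows that, for $s\le1$,
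\begin{equation}
\mathcal E(w)\le s\ \text{ and }\ \E\|w-\bar w\|^2\le sn\quad\Longrightarrow\quad\mathcal E(\bar w)\le C\sqrt s.\label{pf:pert}
\end{equation}

\emph{Duality.} Let $L\le\infty$. For positive definite $\Sigma$ the minimizing weights in $\Psi_L(\Sigma)$ are unique, so $\Psi_L$ is differentiable with gradient $\E[(w-\one)(w-\one)']$. Let $\Sigma_*$ solve (\ref{eq:prog}), with optimal value $\Delta_L$, weights $w_L$ and gradient $C_L$. The first-order condition is
\[
\tr\{(C_L-Q)\Sigma\}\le\tr\{(C_L-Q)\Sigma_*\}=\Delta_L\quad\text{for all }\rho I\preceq\Sigma\preceq I.
\]
Choose $\Sigma$ equal to one on the positive eigenspace of $C_L-Q$ and to $\rho$ on its complement. Since $C_L\succeq0$, we get
\begin{equation}
n\mathcal E(w_L)\le\Delta_L+\rho\tr Q.\label{pf:dual}
\end{equation}
The vector $w_L$ is the fixed point of $w\mapsto O[w-\Sigma_*(w-\one)]_L$, which is a contraction with factor $1-\rho$.

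\emph{Bounded weights suffice.} By hypothesis $\Delta_\infty\le o(n)$, so $\mathcal E(w_\infty)\le C\rho$ for large $n$. Comparison with $w=0$ gives $\rho\|w_\infty-\one\|^2\le2n$. Hence a fixed number $k$ of iterations of the contraction for $L=\infty$, started at zero, approximates $w_\infty$ with squared error at most $\rho n/2$.

Let $\bar w$ be this iterate evaluated at the independent assignments of Lemma \ref{lem:couple}(a). At each iteration, the change of assignment adds an error $(O-\bar O)x$, where $x$ is a function of the independent assignments with $\|x\|^2=O(n)$. This error has mean square $O(\sqrt n)$. So $\E\|\bar w-w_\infty\|^2\le\rho n$ for large $n$.

For $L\ge1$, let $\mathcal I=\{a:\E\bar w_a^2>\sqrt L\}$. Then $|\mathcal I|\le Cn/(\rho\sqrt L)$, and
\[
\sum_{a\in\mathcal I}\E(w_{\infty,a}-1)^2\le\|Q\|\,|\mathcal I|+n\mathcal E(w_\infty).
\]
Each $\bar w_a$ is a polynomial of degree at most $k$. For $a\notin\mathcal I$, (F3) gives $\E(|\bar w_a|-L)_+^2\le\E\bar w_a^4/L^2\le C^k/L$. Consequently, for a large $L$ depending on $\rho$ but not on $n$,
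\[
\E\|w_\infty-[w_\infty]_L\|^2\le C\rho n.
\]
The clipped weights are feasible for $\Psi_L$, so (\ref{pf:pert}) gives $\Delta_L\le n\mathcal E([w_\infty]_L)\le C\sqrt\rho\,n$. By (\ref{pf:dual}), $\mathcal E(w_L)\le C\sqrt\rho$. From now on $L$ and $\Sigma_*$ refer to this choice.

\emph{Smoothing.} Let $T$ mark the $n_1$ smallest coordinates of $G$. Then $\E\|O(G)-O\|_F^2\le C\gamma n+o(n)$, and the iterates (\ref{eq:w}) satisfy
\[
\|w^{k+1}-w_L\|\le(1-\rho)\|w^k-w_L\|+\gamma\sqrt{2n}+L\|O(G)-O\|_F.
\]
For large $K$ and small $\gamma$, it follows that $\E\|w^K-w_L\|^2\le\rho n$. Then (\ref{pf:pert}) gives $\mathcal E(w^K)\le C\rho^{1/4}$, and (a) follows by taking $\rho$ small.

\emph{Derivatives.} Put $x^k=(I-\Sigma_*)w^k+\Sigma_*\one$. Then $w_a^{k+1}=f_a(G_{i(a)},x_a^k)$, where $i(a)$ is the unit of coordinate $a$, and the functions $f_a$ have uniformly bounded first and second derivatives. By induction, $\|\nabla x^k\|$ and $\|\nabla w^k\|$ are $O(1)$ uniformly in $G$. This proves (b).

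Define $b^K=\zeta$ and $b^k=(I-\Sigma_*)\diag\{\partial_xf_a(G_{i(a)},x_a^k)\}\,b^{k+1}$. Thus $b^k=M_k\zeta$, where the random matrix $M_k$ has norm $O(1)$ and does not depend on $\zeta$. Let $\mathcal A$ consist of the rows of $\E M_1,\ldots,\E M_K$. If $J_{k,a}$ is the $2\times n$ Jacobian of $(G_{i(a)},x_a^k)$, the chain rule gives
\[
\nabla^2(\zeta'w)=\sum_{k=0}^{K-1}\sum_{a=1}^{2n}b_a^{k+1}J_{k,a}'(\nabla^2f_a)J_{k,a}.
\]
Since $\|\sum_aJ_{k,a}'J_{k,a}\|=O(1)$, the Hessian has norm $O(1)\max_{1\le k\le K}\|b^k\|_\infty$. It remains to show that $\E\|b^k\|_\infty^4=o(n^2)$, which we do by downward induction.

By hypothesis, $\|\E b^k\|_\infty=o(\sqrt n)$ for every $k$. This settles $k=K$. Differentiating the recursion for $b^k$ shows that
\[
\|\nabla b^k\|=O(1)\max_{l>k}\|b^l\|_\infty,\qquad\|\nabla b^k\|_F=O(1)\max_{l>k}\|b^l\|=O(\sqrt n).
\]
By (F1) and the induction hypothesis,
\[
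\E\|b^k-\E b^k\|_\infty^4\le C\sum_a\E\|\nabla b_a^k\|^4\le C\,\E[\|\nabla b^k\|^2\|\nabla b^k\|_F^2]=o(n^2).\qedhere
\]
\end{proof}

\begin{lem}\label{lem:paths}
Suppose that Assumption (i) holds, and that $\Omega$ is non-random with $\|\Omega\|=O(1)$ and $|\Omega|_4^4=o(n)$. Let $X=\diag(\chi_i)$, $x_k=(\Omega X)^k\one$ and $\Lambda=\Omega\circ\Omega$. For fixed $k,l\ge0$,
\begin{equation}
\big\|\E[(Xx_k)(Xx_l)']-1\{k=l\}\diag(\Lambda^k\one)\big\|_*=o(n).\label{pf:paths}
\end{equation}
In particular, $\|\E[Xx_k]\|^2=o(n)$.
\end{lem}

\begin{proof}
In this proof constants may depend on the fixed indices. The last claim follows from (\ref{pf:paths}), because $\|\E[Xx_k]\|^2\le\|\E[(Xx_k)(Xx_k)']\|$ and $\|\Lambda^k\one\|_\infty\le C$. By telescoping, the coupling of Lemma \ref{lem:couple}(a) changes $Xx_k$ by $O(\sqrt n)$ in mean square. So we may take the $T_i$ independent.

Let $W_j=(\Omega X)^j\Omega$. For a given $k$, put
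\[
N_{im}=\sum_{j<k}|(W_j)_{im}|,\qquad q_m=\sum_{j<k}|x_{j,m}|.
\]
The rows and columns of $N$ have bounded Euclidean norms, and $\|q\|\le C\sqrt n$. Let a bar denote the effect of flipping $T_m$, and let $e_m$ be the $m$-th coordinate vector. Telescoping gives
\[
W_k-\bar W_k=(\chi_m-\bar\chi_m)\sum_{a+b=k-1}\bar W_ae_me_m'W_b,
\]
and the same identity for $x_k-\bar x_k$ with $x_b$ in place of $W_b$. Exchanging the roles of barred and unbarred matrices shows that $\bar W_ae_m$ is a linear combination of $W_0e_m,\ldots,W_ae_m$ with bounded coefficients. Hence, for $j\le k$,
\begin{equation}
|\partial_m(W_j)_{il}|\le CN_{im}N_{ml},\qquad|\partial_mx_{j,i}|\le CN_{im}q_m.\label{pf:der}
\end{equation}

\emph{First, $\E|W_k|_4^4=o(n)$ for every $k$.} This holds for $k=0$. Suppose that it holds below $k$, so that $\E|N|_4^4=o(n)$ and hence $\E\sum_mN_{mm}^2=o(n)$. The matrix $N\circ N$ has bounded row and column sums, and so has bounded norm. By (F3) and (\ref{pf:der}),
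\[
\E|W_k-\E W_k|_4^4\le C\,\E\|(N\circ N)^2\|_F^2\le C\,\E|N|_4^4=o(n).
\]
Also $\E W_k=\Omega\,\E[XW_{k-1}]$, and the $(m,l)$ entry of $\E[XW_{k-1}]$ is $\E[\partial_m(W_{k-1})_{ml}]$. Thus $|\E W_k|_4^4\le C\|\E W_k\|_F^2\le C\,\E\sum_mN_{mm}^2=o(n)$.

\emph{Next, we prove (\ref{pf:paths}) by induction on the larger index $k$.} Suppose that it holds when both indices are below $k$. We have $x_0=\one$ and $x_j=\Omega Xx_{j-1}$, and the nuclear norm bounds the sum of the absolute diagonal entries. Therefore
\begin{equation}
\sum_i\big|\E[x_{j,i}x_{l,i}]-1\{j=l\}(\Lambda^j\one)_i\big|=o(n)\qquad\text{for }j,l\le k.\label{pf:diag}
\end{equation}
When exactly one index is zero, this uses the bound on the means. By (\ref{pf:diag}), the coordinates with $\E x_{j,i}^2>2\|\Lambda^j\one\|_\infty+1$ have total second moment $o(n)$. The other coordinates have bounded fourth moments by (F3). Hence
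\begin{equation}
\lim_{L\to\infty}\limsup_{n\to\infty}n^{-1}\E\|q^{>L}\|^2=0,\qquad q_i^{>L}=q_i1\{q_i>L\}.\label{pf:ui}
\end{equation}

Fix $l\le k$ and put $f=x_k$, $h=x_l$, $\tilde f_i=\E_if_i$ and $\tilde h_i=\E_ih_i$. By (\ref{pf:der}) and (\ref{pf:ui}),
\[
\E\|f-\tilde f\|^2=\sum_i\E(\partial_if_i)^2\le C\,\E\sum_iN_{ii}^2q_i^2=o(n),
\]
and likewise for $h$. For any non-random $M$ with $\|M\|\le1$, integrating over $T_i$ and $T_j$ gives
\[
\E[(X\tilde f)'M(X\tilde h)]=\sum_iM_{ii}\E[\tilde f_i\tilde h_i]+\sum_{i\ne j}M_{ij}\E[\partial_jf_i\,\partial_ih_j].
\]
By (\ref{pf:diag}), the first sum is $1\{k=l\}\sum_iM_{ii}(\Lambda^k\one)_i+o(n)$. The matrix $N\circ N'$ has bounded row and column sums, so the second sum is bounded in absolute value by
\[
C\,\E\sum_{i,j}|M_{ij}|N_{ij}N_{ji}q_iq_j\le CL^2\|M\|_F\,\E|N|_4^2+C\sqrt n\,\E\|q^{>L}\|.
\]
Since $\|M\|_F\le\sqrt n$, (\ref{pf:ui}) shows that it is $o(n)$, uniformly in $M$. Duality between the operator and nuclear norms gives (\ref{pf:paths}).
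\end{proof}

\begin{lem}\label{lem:couple}
Split the units uniformly at random into groups of sizes $m_1,m_0>0$ and $n-m_1-m_0$, where each nonzero size is of order $n$. Let $\tilde y$ have entry $(n/m_t)y_a$ at the arm $t$ coordinate of each unit in group $t$, and zero elsewhere. The following hold uniformly over $\|y\|_\infty\le B$.
\begin{description}
\item[(a)] The group labels can be coupled with independent labels that have the same marginal laws, so that, given the independent labels, each unit's two labels differ with probability at most $\Delta$, where $\E\Delta=O(n^{-1/2})$.
\item[(b)] For any $O(n)$ non-random vectors $a$ of norm $O(1)$, $\E\max_a|a'(\tilde y-y)|=O(n^{1/4})$.
\item[(c)] If $Q$ is estimable with $\|Q\|=O(1)$, then $\hat q$ in (\ref{eq:qhat}), formed from this $\tilde y$ with $\pi_a=m_t/n$, satisfies $\E|\hat q-y'Qy|=o(n)$.
\end{description}
\end{lem}

\begin{proof}
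Part (a) is the coupling of H\'ajek (1960). Draw independent labels, remove the excess at random from each group that is too large, and reassign the removed units at random to fill the other groups. The result is uniform by symmetry, and each excess has mean $O(\sqrt n)$.

Under this coupling, the change in $\tilde y$ has mean square $O(\sqrt n)$. So the maximum in (b) changes by $O(n^{1/4})$ in mean, and $\hat q$ changes by $O(n^{3/4})$. With independent labels, Hoeffding's inequality bounds the mean of the maximum by $O(\sqrt{\log n})$, and $\hat q$ is unbiased because $Q$ is estimable. Changing the label of unit $i$ changes $\hat q$ by $O(1+|(Q\tilde y)_i|+|(Q\tilde y)_{n+i}|)$. The Efron--Stein inequality then gives $\V(\hat q)=O(n)$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AF} Anderson, G. W. and B. Farrell (2014). Asymptotically liberating sequences of random unitary matrices. \emph{Advances in Mathematics} 255.
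\bibitem{AK} Armstrong, T. B. and M. Koles\'ar (2021). Finite-sample optimal estimation and inference on average treatment effects under unconfoundedness. \emph{Econometrica} 89.
\bibitem{AL} Aronow, P. M. and P. Lopatto (2026). Minimax unbiased estimation for finite populations with bounded outcomes. arXiv:2605.20572.
\bibitem{AM} Aronow, P. M. and J. A. Middleton (2013). A class of unbiased estimators of the average treatment effect in randomized experiments. \emph{Journal of Causal Inference} 1.
\bibitem{BBLM} Boucheron, S., O. Bousquet, G. Lugosi and P. Massart (2005). Moment inequalities for functions of independent random variables. \emph{Annals of Probability} 33.
\bibitem{CO} \c{C}akmak, B. and M. Opper (2019). Memory-free dynamics for the Thouless--Anderson--Palmer equations of Ising models with arbitrary rotation-invariant ensembles of random coupling matrices. \emph{Physical Review E} 99.
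\bibitem{CMA} Chang, H., J. A. Middleton and P. M. Aronow (2024). Exact bias correction for linear adjustment of randomized controlled trials. \emph{Econometrica} 92.
\bibitem{Ch} Chatterjee, S. (2009). Fluctuations of eigenvalues and second order Poincar\'e inequalities. \emph{Probability Theory and Related Fields} 143.
\bibitem{CL} Cheng, C.-S. and K.-C. Li (1983). A minimax approach to sample surveys. \emph{Annals of Statistics} 11.
\bibitem{CMO} Chiang, H. D., Y. Matsushita and T. Otsu (2023). Regression adjustment in completely randomized experiments with many covariates. arXiv:2302.00469.
\bibitem{DS} Deville, J.-C. and C.-E. S\"arndal (1992). Calibration estimators in survey sampling. \emph{Journal of the American Statistical Association} 87.
\bibitem{DLS} Dudeja, R., Y. M. Lu and S. Sen (2023). Universality of approximate message passing with semirandom matrices. \emph{Annals of Probability} 51.
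\bibitem{Fr} Freedman, D. A. (2008). On regression adjustments to experimental data. \emph{Advances in Applied Mathematics} 40.
\bibitem{Ha} H\'ajek, J. (1960). Limiting distributions in simple random sampling from a finite population. \emph{Publications of the Mathematical Institute of the Hungarian Academy of Sciences} 5.
\bibitem{JLMZ} Jiang, L., L. Li, K. Miao and Y. Zhang (2023). Adjustment with many regressors under covariate-adaptive randomizations. arXiv:2304.08184.
\bibitem{Ku} Kunisky, D. (2023). Generic MANOVA limit theorems for products of projections. arXiv:2301.09543.
\bibitem{LD} Lei, L. and P. Ding (2021). Regression adjustment in completely randomized experiments with a diverging number of covariates. \emph{Biometrika} 108.
\bibitem{Lin} Lin, W. (2013). Agnostic notes on regression adjustments to experimental data: reexamining Freedman's critique. \emph{Annals of Applied Statistics} 7.
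\bibitem{LSLD} Lu, X., L. Shi, H. Liu and P. Ding (2025). Conditional cross-fitting for unbiased machine-learning-assisted covariate adjustment in randomized experiments. Preprint.
\bibitem{LYW} Lu, X., F. Yang and Y. Wang (2025). Debiased regression adjustment in completely randomized experiments with moderately high-dimensional covariates. \emph{Annals of Statistics}; arXiv:2309.02073.
\bibitem{Ne} Neyman, J. (1923). On the application of probability theory to agricultural experiments. Translated in \emph{Statistical Science} 5 (1990).
\bibitem{NGDL} Niu, C., S. Garg, M. Derezi\'nski and Z. Liao (2026). Debiasing random oblique projections for subsampled OLS and fast CUR in high dimensions. arXiv:2605.24955.
\bibitem{OD} O'Donnell, R. (2014). \emph{Analysis of Boolean Functions}. Cambridge University Press.
\bibitem{Pin} Pinsker, M. S. (1980). Optimal filtering of square-integrable signals in Gaussian noise. \emph{Problems of Information Transmission} 16.
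\bibitem{Pis} Pisier, G. (1986). Probabilistic methods in the geometry of Banach spaces. \emph{Lecture Notes in Mathematics} 1206.
\bibitem{RLTV} Robins, J., L. Li, E. Tchetgen and A. van der Vaart (2008). Higher order influence functions and minimax estimation of nonlinear functionals. \emph{IMS Collections} 2.
\bibitem{So} Song, D. (2025). Neumann-series corrections for regression adjustment in randomized experiments. arXiv:2511.08539.
\bibitem{SDT} Sudijono, T., E. Dobriban and E. Tchetgen Tchetgen (2026). Sharp minimax theory for randomized experiments. arXiv:2608.13822.
\bibitem{WDTT} Wager, S., W. Du, J. Taylor and R. Tibshirani (2016). High-dimensional regression adjustments in randomized experiments. \emph{Proceedings of the National Academy of Sciences} 113.
\bibitem{ZWLZ} Zhao, S., X. Wang, L. Liu and X. Zhang (2024). Covariate adjustment in randomized experiments motivated by higher-order influence functions. arXiv:2411.08491.
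\end{thebibliography}

\end{document}
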